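\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Modular forms and braid arrangements]
{Modular forms and the hypergeometric periods of braid arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We assign rational weights to the hyperplanes of the braid
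arrangements, whose complements are the moduli spaces $M_{0,n}$. We
show that these weighted arrangements produce the modular forms of all
levels and all weights $k\geq 2$. The critical $L$-values and the
iterated integrals of cusp forms with algebraic coefficients are
linear combinations of hypergeometric integrals. The Galois
representation of every newform, restricted to a cyclotomic field,
occurs in the cohomology of rank one local systems. The proofs rest on
a formula which expresses a period matrix of $m$-dimensional Selberg
integrals through the theta functions of degree $2m$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal B_d$ be the arrangement in $\R^d$ formed by the
hyperplanes $t_a=0$, $t_a=1$ and $t_a=t_b$. Its complex complement is
the moduli space $M_{0,d+3}$. Let $f_H$ be the equation of a
hyperplane $H$, and let $\al_H$ be a rational number, the weight of
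$H$. The weighted arrangement has the hypergeometric integrals
\begin{equation}\label{KN}
\int_{0<t_1<\dots<t_d<1}\ \prod_H |f_H|^{\al_H}\ dt_1\cdots dt_d .
\end{equation}
It also has Galois representations, namely the $\ell$-adic cohomology
groups of the rank one local system defined by $\prod f_H^{\al_H}$.

\medskip
\noindent{\bf Example 1.}
For $d=1$, the integral is Euler's beta function. The Galois
representations come from the Fermat curves and are given by Jacobi
sums \cite{W}. For any $d$ and integer weights, a convergent integral
\eqref{KN} is a rational combination of multiple zeta values, by a
theorem of Brown \cite{B1}.
\medskip

Varchenko \cite{V} and Douai and Terao \cite{DT} evaluated the
determinant of the period matrix of a weighted arrangement through
Euler's gamma function. Mukherjee and Varchenko \cite{MV} compared
such determinants in different dimensions. Thus the determinants are
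of the same nature as the integrals with $d=1$. We ask what the
entries are. Which numbers, and which Galois representations, do the
weighted arrangements $\mathcal B_d$ produce?

Particular modular forms are known to come from hypergeometric series,
see the surveys \cite{DM, RV}. Here we obtain all of them. Let $f$ be
a newform of weight $k\geq2$ and of any level.
\begin{enumerate}
\item[$\bullet$] The values $L(f,1),\dots,L(f,k-1)$ are linear
combinations of convergent integrals \eqref{KN} with coefficients in
$\Qb[1/\pi]$. So are the iterated integrals of such forms, see Theorem
\ref{periods}.
\item[$\bullet$] Over a cyclotomic field and up to a Tate twist, the
Galois representation of $f$ occurs in the cohomology of the weighted
arrangements $\mathcal B_d$, see Theorem \ref{main}.
\end{enumerate}
These two theorems are our main results. Modular forms are usually
found in the moduli spaces of curves of genus one \cite{De, CF}. The
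theorems say that abelian covers of the moduli spaces of genus zero
are enough.

The difficulty lies in the level. Let $\la=\la(\tau)$ be Legendre's
modular function. The modular curves are in general non-solvable
covers of the $\la$-line, so modular functions cannot be written in
radicals of $\la$. We write them as integrals of radicals.

\medskip
\noindent{\bf Example 2.}
Let $0\leq j\leq m$, $0<\la<1$ and $q=e^{\pi i\tau}$. Let $\Delta_j$
be the domain $0<t_1<\dots<t_j<\la$, \ $1<t_{j+1}<\dots<t_m$. A
special case of Theorem \ref{theta} is
\begin{multline*}
\int_{\Delta_j}\ \prod_{a=1}^m t_a\,|t_a(t_a-1)(t_a-\la)|^{\frac1{4m}-1}
\prod_{a<b}(t_b-t_a)^{\frac1m}\ dt\\
=\ \frac{c_j}{(1-\la)^{m/2}}\cdot
\frac{\sum_{n\equiv\pm j\ (2m)}\ q^{n^2/2m}}{\sum_{n\in\Z}\ q^{n^2}}\ ,
\end{multline*}
where $c_j$ is an explicit product of values of the gamma function and
a power of $2$.

\medskip
\noindent{\bf Example 3.}
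For $m=j=1$, this is the classical evaluation
$$
\int_0^\la \frac{t\,dt}{(t(1-t)(\la-t))^{3/4}}\ =\
B\Big(\frac14,\frac14\Big)\sqrt{\frac{1-\sqrt{1-\la}}{2(1-\la)}}\ .
$$

We do not decide whether every period is a combination of integrals
\eqref{KN}. Also, Theorem \ref{main} concerns Galois representations,
and we construct no algebraic correspondence.

Section \ref{sec arr} introduces the arrangements and their integrals.
Section \ref{sec theta} evaluates a period matrix through theta
functions. The main results are stated in Section \ref{sec mod}, and
the proofs are collected in Section \ref{sec proofs}. Appendix A
computes the determinant of the period matrix. Appendix B derives
identities between integrals of different dimensions.

\medskip
Several ingredients are known. Equation \eqref{pde} is a case of the
equations for Coulomb gas integrals in \cite{DF, SV}. The passage from
the heat equation to an equation for polynomials goes back to Jacobi.
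The link between conformal blocks on the sphere and the heat equation
on the torus appears in the work of Fateev, Litvinov, Neveu and Onofri
\cite{FLNO}; see also \cite{CGL}. This is the earlier work closest to
Theorem \ref{theta}. In a related direction, Rowell and Wenzl
\cite{RW} obtained braid group representations of Weil type from
quantum groups. We know of no earlier statement of Theorems
\ref{periods} and \ref{main}.

\section{Arrangements and integrals}\label{sec arr}

\subsection{Periods of braid arrangements}
Denote by $U_d$ the complement of $\mathcal B_d$, regarded as a scheme
over $\Z$. A {\it monomial} is a function $\pm\prod f_H^{e_H}$ with
$e_H\in\Z$. The monomials are exactly the invertible functions on
$U_d$. The connected components of $U_d(\R)$ are called {\it domains}.

Let $\PP\subset\C$ be the $\Qb[1/\pi]$-span of all convergent
integrals $\int_\Delta\prod|f_H|^{\al_H}dt$, where $d\geq0$, the
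weights are rational, and $\Delta$ is a domain of $\mathcal B_d$.

\begin{lemma}\label{ring}
The space $\PP$ is a ring and is spanned by the convergent integrals
\eqref{KN}. For positive rational $a,b$, the number $B(a,b)$ is
invertible in $\PP$. The ring contains the convergent integrals with
additional factors $\log t_a$ and $\log(1-t_a)$, where $0<t_a<1$ on
$\Delta$.
\end{lemma}
See Section \ref{pf ring} for the proof.

\subsection{The Selberg arrangement}
Let $X=U_1$ be the line with coordinate $\la\neq0,1$. Let
$\pi:U_{m+1}\to X$ be the projection to the last coordinate, and
$U_\la$ its fiber. Put
\begin{enumerate}
\item[$\bullet$] $p(x)=x(x-1)(x-\la)$,
\item[$\bullet$] $\Phi=\prod_{a=1}^m p(t_a)^{\al}\prod_{a<b}(t_b-t_a)^{2\ga}$,
\item[$\bullet$] $\Psi=\prod_{a=1}^m(t_a-x)$.
\end{enumerate}
On a real domain we use the absolute values of the factors of $\Phi$.

\begin{lemma}\label{lem pde}
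Let $\al,\ga\in\C$. Let $I(x,\la)$ be the integral of $\Psi\Phi\,dt$
over a flat family of compact twisted cycles in $U_\la$. Then
\begin{multline}\label{pde}
\la(\la-1)\,I_\la\ =\ \ga\,p\,I_{xx}+\big((\al+1)p_x-x(x-1)\big)I_x\\
-m\big(3\al+2+(m-1)\ga\big)(x-\la)\,I .
\end{multline}
\end{lemma}
See Section \ref{pf pde} for the proof.

The right side of \eqref{pde} preserves the polynomials in $x$ of
degree at most $m$. Hence \eqref{pde} is a linear system of rank $m+1$
on $X$. From now on,
\begin{equation}\label{weights}
\ga=\frac1{2m}\ ,\qquad \al=\frac{\ga}2-1 .
\end{equation}
For these weights the system reads
\begin{equation}\label{pde2}
\la(\la-1)\,I_\la+x(x-1)\,I_x\ =\
\ga\Big(p\,I_{xx}+\frac{p_x}2\,I_x\Big)+\frac{2m-1}4\,(x-\la)\,I .
\end{equation}

\subsection{Regularization}\label{reg}
Let $\OO$ be the ring of germs of holomorphic functions at $\ep=0$.
Let $\Phi_\ep$ be the function $\Phi$ with the parameters $\al+\ep$
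and $\ga+\ep$. Its branches span a local system $\LL$ of free
$\OO$-modules of rank one.

We use the standard regularization of a domain \cite{AK, KY}. Let
$0<\la<1$, and let $\Delta\subset U_\la(\R)$ be a domain over which
the integral of $\Psi\Phi_\ep\,dt$ converges for small $\ep$. Then
there is a class ${\rm reg}\,\Delta\in H_m(U_\la,\LL)$, flat in $\la$,
such that
$$
\int_{{\rm reg}\,\Delta}\Psi\Phi_\ep\,dt\ =\
\prod_D\big(e^{2\pi i\,\al_D(\ep)}-1\big)\int_\Delta\Psi\Phi_\ep\,dt .
$$
Here all edges of the projective arrangement are blown up, $D$ runs
over the divisors which bound $\Delta$, and $\al_D(\ep)$ is the order
of $\Phi_\ep$ along $D$.

For a finite edge, $\al_D$ is the sum of the weights of the
hyperplanes through it. For an edge at infinity, $-\al_D$ is the sum
of the weights of the finite hyperplanes not through it. In both cases
$\al_D$ is not constant in $\ep$. So the product is a nonzero element
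of $\OO$.

\subsection{Selberg's formula}
By \cite{S}, for $a,b>0$ we have
\begin{multline*}
S_j(a,b):=\int_{0<s_1<\dots<s_j<1}\ \prod_i s_i^{a-1}(1-s_i)^{b-1}
\prod_{i<l}(s_l-s_i)^{2\ga}\,ds\\
=\ \prod_{i=0}^{j-1}
\frac{\Gamma(a+i\ga)\,\Gamma(b+i\ga)\,\Gamma((i+1)\ga)}
{\Gamma(a+b+(j+i-1)\ga)\,\Gamma(\ga)}\ .
\end{multline*}
Put
$$
S_j=S_j(\ga/2,\ga/2)\ ,\qquad c_j=4^{-j(m-j)/m}\,S_j\,S_{m-j}\ .
$$
In Selberg's product, the arguments in the numerator and in the
denominator have the same sum. Also
$\Gamma(\ga/2)^n/\Gamma(n\ga/2)=\prod_{i=1}^{n-1}B(i\ga/2,\ga/2)$. By
Lemma \ref{ring}, the numbers $c_j$ are therefore invertible in $\PP$.

\section{Theta functions}\label{sec theta}

\subsection{Jacobi's functions}
Let $\tau$ lie in the upper half-plane $\HH$, and let
$q=e^{\pi i\tau}$. Let $\vt_1,\dots,\vt_4$ be Jacobi's theta
functions, normalized so that
$\vt_4(z)=\sum(-1)^nq^{n^2}e^{2\pi inz}$. Put
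$$
\theta_i=\vt_i(0),\qquad \la=\frac{\theta_2^4}{\theta_3^4}=16q+\cdots,
\qquad x(z,\tau)=\frac{\theta_2^2\,\vt_1(z)^2}{\theta_3^2\,\vt_4(z)^2}\ ,
\qquad \kappa=4\pi^2\theta_3^4 .
$$
The function $\la$ identifies $\HH/\Gamma(2)$ with $X(\C)$, and
$1-\la=\theta_4^4/\theta_3^4$. The function $x$ is the even elliptic
function of degree two with the values $0,1,\infty$ at
$z=0,\,(1+\tau)/2,\,\tau/2$. We need the classical formulas \cite{WW}
\begin{equation}\label{jacobi}
\begin{gathered}
\partial_z^2\vt_i=4\pi i\,\partial_\tau\vt_i\ ,\qquad
4\pi i\,\frac{d\la}{d\tau}=\kappa\,\la(\la-1),\\
(\partial_zx)^2=\kappa\,p(x),\qquad
\partial_z^2\log\vt_4=4\pi i\,\frac{d\log\theta_4}{d\tau}-\frac\kappa4\,x .
\end{gathered}
\end{equation}

\subsection{Theta polynomials}
For $j=0,\dots,m$, put
$$
\Theta_j(z,\tau)=\sum_{n\equiv\pm j\ (2m)}q^{n^2/2m}\,e^{2\pi inz},
$$
where each integer $n$ is counted once. The quotient
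$\Theta_j/\vt_4^{2m}$ is an even elliptic function. Its only pole is
at $\tau/2$ and has order at most $2m$. Hence
$$
\theta_3^{2m-1}\,\frac{\Theta_j(z,\tau)}{\vt_4(z)^{2m}}\ =\ P_j\big(x(z,\tau),\tau\big),
$$
where $P_j$ is a polynomial in $x$ of degree at most $m$. For every
$\tau$, the functions $\Theta_j$ are linearly independent. So
$P_0,\dots,P_m$ form a basis of the space of such polynomials.

\begin{lemma}\label{heat}
The polynomials $P_0,\dots,P_m$ form a basis of solutions of
\eqref{pde2}.
\end{lemma}
See Section \ref{pf heat} for the proof.

\subsection{The period matrix}
For $0<\la<1$ and the domains $\Delta_j$ of Example 2, put
$$
J_j(x,\la)=\int_{\Delta_j}\Psi\Phi\,dt .
$$
The coefficients of $J_0,\dots,J_m$ in the basis $(-x)^i$ form the
{\it period matrix} ${\rm PM}(\la)$ of size $m+1$.

\begin{theorem}\label{theta}
Let the weights be given by \eqref{weights}, and let $\tau$ be purely
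imaginary. Then for $j=0,\dots,m$ and all $z$,
$$
\int_{\Delta_j}\ \prod_{a=1}^m\big(t_a-x(z,\tau)\big)\ \Phi\,dt\ =\
c_j\,\theta_3^{2m-1}\,\frac{\Theta_j(z,\tau)}{\vt_4(z)^{2m}}\ .
$$
That is, $J_j=c_jP_j$.
\end{theorem}
See Section \ref{pf theta} for the proof.

\subsection{Monodromy}
Call a function on $\HH$ {\it arithmetic} if it is a modular function
for a congruence subgroup, is holomorphic on $\HH$, and has algebraic
Fourier coefficients. Let $\Gamma_*\subset\Gamma(2)$ be the kernel of
the monodromy representation of \eqref{pde2}.

\begin{lemma}\label{mono}
Let $m$ be divisible by $4$.
\begin{enumerate}
\item[(i)] The coefficients of the polynomials $P_j$ are arithmetic.
In particular, $\Gamma_*$ has finite index.
\item[(ii)] We have $\Gamma_*\subset\pm\Gamma(m)$.
\item[(iii)] Every arithmetic function for $\Gamma(m)$ is a polynomial
in the coefficients of the $P_j$ over the ring
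$\Qb[\la,\la^{-1},(1-\la)^{-1}]$.
\end{enumerate}
\end{lemma}
See Section \ref{pf mono} for the proof.

\section{Modular forms}\label{sec mod}

\subsection{Periods}
Let $f_1,\dots,f_r$ be holomorphic modular forms for congruence
subgroups, of integer weights $k_s\geq2$, with algebraic Fourier
coefficients. Let $j_s$ be integers with $0\leq j_s\leq k_s-2$. Put
$w=\la(1-\la)$ and
$$
Z(\ep)=\int_{v_1>\dots>v_r>0}\ \prod_{s=1}^r
f_s(iv_s)\,v_s^{j_s}\,w(iv_s)^{\ep}\,dv_s .
$$
The integral converges for ${\rm Re}\,\ep>0$. For cusp forms it also
converges near $\ep=0$, and $Z(0)$ is one of the iterated integrals
studied by Manin \cite{Ma} and Brown \cite{B2}.

\begin{theorem}\label{periods}
The function $Z$ continues meromorphically to $\ep=0$, and all its
Laurent coefficients there lie in $\PP$. In particular, if $f$ is a
newform of weight $k\geq 2$ and of any level, then
$$
L(f,1),\ \dots,\ L(f,k-1)\ \in\ \PP .
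$$
\end{theorem}
See Section \ref{pf periods} for the proof.

\subsection{Hypergeometric representations}
Fix $m$ divisible by $4$, a prime $\ell$, and an isomorphism
$\Qb_\ell\cong\C$. Let $K=\Q(\mu_{8m})$, and let $G_K$ be its absolute
Galois group. Varieties are now taken over $K$, and their cohomology
is taken over $\Qb$.

Fix a faithful character of $\mu_{4m}$. For a monomial $F$, the cover
$y^{4m}=F$ then defines a rank one $\Qb_\ell$-sheaf $L(F)$ on $U_d$.
These are the local systems of $\mathcal B_d$ with weights in
$\frac1{4m}\Z$. The sign of $F$ is irrelevant, since $-1$ is a $4m$-th
power in $K$. The sheaves $R^i\pi_!L(F)$ on $X$ are lisse, since
$\pi:U_{d+1}\to X$ is a topological fiber bundle.

A {\it constituent} is an irreducible subquotient.
\begin{enumerate}
\item[$\bullet$] A representation of $G_K$ is {\it hypergeometric} if
each of its constituents is a constituent of some
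$H^i_c(U_d,L(F))(r)$.
\item[$\bullet$] A lisse sheaf on $X$ is {\it hypergeometric} if each
of its constituents is a constituent of some $R^i\pi_!L(F)(r)$.
\end{enumerate}
Both classes are closed under subquotients, extensions and Tate
twists.

\begin{lemma}\label{tensor}
Both classes are closed under tensor products. The dual of a
hypergeometric representation is hypergeometric. A hypergeometric
representation, regarded as a geometrically constant sheaf on $X$, is
a hypergeometric sheaf.
\end{lemma}

For $s\in\{0,1,\infty\}$, let $I_s$ be the inertia group at $\la=s$.

\begin{lemma}\label{push}
If $\FF$ is a hypergeometric sheaf, then the representations
$\FF^{I_s}$ and $H^i_c(X,\FF)$ are hypergeometric.
\end{lemma}
See Sections \ref{pf tensor} and \ref{pf push} for the proofs.

\subsection{Modular curves and newforms}
Let $Y$ be the moduli curve of elliptic curves with a basis of the
$m$-torsion having a fixed Weil pairing. The map $\la:Y\to X$ is a
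geometrically connected \'etale Galois cover over $K$, with the group
$G_0=\Gamma(2)/\pm\Gamma(m)$. All cusps of $Y$ are rational over $K$,
see \cite{KM}.

\begin{theorem}\label{cover}
The sheaf $\la_*\Qb_\ell$ is hypergeometric.
\end{theorem}

\begin{theorem}\label{main}
Let $f$ be a newform of weight $k\geq2$, with any character, whose
level divides $m$. Let $\rho_f$ be its $\ell$-adic Galois
representation. Then the restriction of $\rho_f$ to $G_K$ is
hypergeometric. That is, each of its constituents is, up to a Tate
twist, a subquotient of
$$
H^i_c(M_{0,n},\,L)
$$
for some $i$, $n$ and a rank one local system $L$ with weights in
$\frac1{4m}\Z$.
\end{theorem}
See Sections \ref{pf cover} and \ref{pf main} for the proofs.

\section{Proofs}\label{sec proofs}

\subsection{Proof of Lemma \ref{ring}}\label{pf ring}
Up to a set of measure zero, a product of two domains is a union of
domains of a larger braid arrangement. So $\PP$ is a ring.

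The permutations of the $d+3$ marked points act on $U_d$ and permute
the domains transitively. They send monomials to monomials and
multiply $dt$ by a monomial. So one domain for each $d$ is enough.

For $a,b\in(0,1)$ with $a+b\neq1$, we have
$$
B(a,b)\,B(1-a,1-b)=\frac{\pi\sin\pi(a+b)}{(1-a-b)\sin\pi a\,\sin\pi b}\ .
$$
If one of $a$, $b$, $a+b$ is an integer, then $B(a,b)$ lies in $\Qb$
or in $\pi\Qb$. Integer shifts of $a,b$ change $B(a,b)$ by rational
factors, and $\pi=B(1/2,1/2)$. This proves the invertibility.

The last statement follows from $-\log t=\int_t^1ds/s$ and
$-\log(1-t)=\int_0^tds/(1-s)$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem pde}}\label{pf pde}
Put $u_a=1/(x-t_a)$ and $v_a=t_a(t_a-1)u_a$. Then
$$
\Psi_x=\Psi\sum_au_a,\qquad \Psi_{xx}=2\Psi\sum_{a<b}u_au_b,\qquad
\Phi_\la=-\al\,\Phi\sum_a\frac1{t_a-\la}\ .
$$
The function $\sum_a\partial_{t_a}(v_a\Psi\Phi)$ has integral zero
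over a twisted cycle. Since $u_a\Psi$ does not depend on $t_a$, this
function equals $\Psi\Phi$ times
$$
\sum_a\Big((\al+1)(2t_a-1)u_a+\frac{\al\,v_a}{t_a-\la}\Big)
+2\ga\sum_{a<b}\frac{v_a-v_b}{t_a-t_b}\ .
$$
Substitute the identities
\begin{gather*}
(2t_a-1)u_a=(2x-1)u_a-2,\qquad
\frac{v_a-v_b}{t_a-t_b}=x(x-1)u_au_b-1,\\
\frac{v_a}{t_a-\la}=\frac{x(x-1)}{x-\la}\,u_a
+\frac{\la(\la-1)}{(x-\la)(t_a-\la)}-1 .
\end{gather*}
Multiply by $x-\la$ and integrate. As $p_x=(2x-1)(x-\la)+x(x-1)$, the
result is \eqref{pde}. \hfill$\square$

\subsection{Proof of Lemma \ref{heat}}\label{pf heat}
Put $l=\log\vt_4(z)$ and consider the derivation
$\delta=4\pi i\,\partial_\tau-2\,l_z\,\partial_z$. By \eqref{jacobi},
$4\pi i\,l_\tau=l_{zz}+l_z^2$. Hence a function $\vt_4^NF$ is killed
by $\partial_z^2-4\pi iN\partial_\tau$ if and only if
\begin{equation}\label{gauge}
\delta F=\frac1N\,F_{zz}-(N-1)\,l_{zz}\,F .
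\end{equation}

Use $x,\la$ as local coordinates. By \eqref{jacobi},
$\partial_z^2=\kappa\,(p\,\partial_x^2+\frac12p_x\partial_x)$ and
$\delta\la=\kappa\la(\la-1)$. To find $\delta x$, apply \eqref{gauge}
with $N=1$ to $F=\vt_1/\vt_4=\la^{-1/4}x^{1/2}$. This gives
$$
\frac{\delta x}{2x}-\frac\kappa4(\la-1)=\frac\kappa4(2x-1-\la).
$$
Therefore
$\delta=\kappa\big(\la(\la-1)\partial_\la+x(x-1)\partial_x\big)$.

Now apply \eqref{gauge} with $N=2m$ to
$F=\Theta_j/\vt_4^{2m}=\theta_3^{1-2m}P_j$. By the last formula in
\eqref{jacobi},
$$
\delta P_j=\ga\,\partial_z^2P_j
+(2m-1)\Big(\frac\kappa4\,x-\delta\log\frac{\theta_4}{\theta_3}\Big)P_j .
$$
Here $\delta\log(\theta_4/\theta_3)=\frac14\,\delta\log(1-\la)=\kappa\la/4$.
Division by $\kappa$ gives \eqref{pde2}. \hfill$\square$

\subsection{Proof of Theorem \ref{theta}}\label{pf theta}
Substitute $t_a=\la s_a$ for $a\leq j$ and $t_b=1/s_b$ for $b>j$. By
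\eqref{weights}, we have $2\al+2=\ga$ and $-3-3\al-2\ga(m-1)=\al$.
Hence
\begin{multline}\label{scaled}
J_j=\la^{\ga j^2-j}\int\ \prod_{a\leq j}(\la s_a-x)\prod_{b>j}(1-xs_b)
\prod_{a=1}^m\big(s_a(1-s_a)(1-\la s_a)\big)^{\al}\\
\times\prod_{a\leq j<b}(1-\la s_as_b)^{2\ga}
\prod_{a<b\leq j}|s_a-s_b|^{2\ga}\prod_{j<a<b}|s_a-s_b|^{2\ga}\ ds .
\end{multline}
The integral is over a product of two simplices in $(0,1)^m$, and it
converges because $\al>-1$. The same substitution shows that the
integral $J_j(\ep)$ of $\Psi\Phi_\ep\,dt$ converges and is holomorphic
for small $\ep$. By Section \ref{reg} and Lemma \ref{lem pde},
$J_j(\ep)$ solves \eqref{pde} with the shifted parameters. Setting
$\ep=0$, we see that $J_j$ solves \eqref{pde2}. By Lemma \ref{heat},
$$
J_j=\sum_{i=0}^mC_iP_i
$$
with constant $C_i$. We let $\la\to0$ and compare both sides at $x=0$
and at $x=\infty$.

The value $x=0$ corresponds to $z=0$. Put $\sigma_0=1$ and
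$\sigma_i=2$ for $i>0$. Then
$$
P_i(0)\sim\sigma_i\,(\la/16)^{\ga i^2},\qquad
J_j(0)\sim S_j(\ga/2+1,\ga/2)\,S_{m-j}\,\la^{\ga j^2}.
$$
By Selberg's formula,
$$
S_j(\ga/2+1,\ga/2)=S_j\prod_{i=0}^{j-1}\frac{i+1/2}{i+j}=\sigma_j\,4^{-j}S_j .
$$
The exponents $\ga i^2$ increase with $i$. Hence $C_i=0$ for $i<j$,
and $C_j=16^{\ga j^2}4^{-j}S_jS_{m-j}=c_j$.

The value $x=\infty$ corresponds to $z=\tau/2$. We have
$\vt_1(\tau/2)^2=-q^{-1/2}\theta_4^2$. So the coefficient of $x^m$ in
$P_i$ is
$$
(-1)^m\,\frac{\theta_3^{2m-1}}{\theta_4^{2m}}\,\Big(\frac q\la\Big)^{m/2}
\sum_{n\equiv\pm i\ (2m)}q^{\,\ga n^2+n}.
$$
This is asymptotic to a nonzero multiple of $\la^{\ga i^2-i}$. By
\eqref{scaled}, the coefficient of $x^m$ in $J_j$ is
$O(\la^{\ga j^2-j})$. The exponents $\ga i^2-i$ strictly decrease for
$0\leq i\leq m$. Hence $C_i=0$ for $i>j$. \hfill$\square$

\subsection{Proof of Lemma \ref{mono}}\label{pf mono}
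(i) For rational $z$, the series $\Theta_j(z,\tau)$ and
$\vt_i(z,\tau)$ are theta series of weight $1/2$ with algebraic
coefficients, and $\vt_4(z,\tau)$ does not vanish. Hence $x(z,\tau)$
and $P_j(x(z,\tau),\tau)$ are arithmetic. Choose $m+1$ rational
numbers $z$ in $[0,1/2)$. The corresponding values of $x$ are distinct
for all $\tau$, and Lagrange interpolation gives (i).

(ii) Let $E$ be the field generated over $\C$ by the coefficients of
the $P_j$. The group $\Gamma_*$ fixes every element of $E$. Put
$\xi(\tau)=x(1/2m,\tau)$. Since
$\Theta_j(1/2m,\tau)=\cos(\pi j/m)\,\Theta_j(0,\tau)$, we have
$$
P_j(\xi)=h\,\cos(\pi j/m)\,P_j(0),
$$
where $h=(\theta_4/\vt_4(1/2m))^{2m}$ does not depend on $j$. The
polynomials $1$ and $x$ are linear combinations of the $P_j$ over $E$.
Evaluating the first at $\xi$ gives $h\in E$. Evaluating the second
then gives $\xi\in E$.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(2)$,
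the description of $x$ by its values at half-periods shows that
$\xi(g\tau)=x((c\tau+d)/2m,\tau)$. So every $g\in\Gamma_*$ satisfies
$(0,1)g\equiv\pm(0,1)$ modulo $2m$. Changing the sign of $g$, we may
assume that $c\equiv0$ and $a\equiv d\equiv1$. As $\Gamma_*$ is
normal, conjugation by
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ gives
$$
(2,\,2b+1)\equiv(2,1)g\equiv\pm(2,1)\pmod{2m}.
$$
The sign is $+$ because $2m\geq8$. Hence $m$ divides $b$.

(iii) The curve $\HH/\Gamma_*$ is finite and \'etale over $X$. Map it
to $X\times\C^{(m+1)^2}$ by $\la$ and the matrix of coefficients of
the $P_j$. This matrix is invertible, and its values at two different
points over the same $\la$ differ by a nontrivial monodromy matrix. So
the map is finite, injective and immersive, that is, a closed
embedding. By (ii), this proves (iii) with $\C$ in place of $\Qb$. All
functions involved have algebraic Fourier coefficients. Applying a
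$\Qb$-linear projection $\C\to\Qb$ to the constants gives (iii).
\hfill$\square$

\subsection{Proof of Theorem \ref{periods}}\label{pf periods}
Choose $m$ divisible by $4$ so that all $f_s$ are forms for
$\Gamma(m)$. Let $R$ be the ring of arithmetic functions for
$\Gamma(m)$. It is the coordinate ring of $Y$ over $\Qb$. Let $R_0$ be
the integral closure of $\Qb[\la]$ in $R$. Then $R_0$ is a Dedekind
ring, finite over $\Qb[\la]$, and $R=R_0[1/w]$.

Put $D=w\,d/d\la$. Let $\omega_1,\omega_2$ be the integrals of
$|p(t)|^{-1/2}dt$ over $(0,\la)$ and $(\la,1)$. Let $\eta_1,\eta_2$ be
the integrals of $\frac12(\la-t)|p(t)|^{-1/2}dt$ over the same
intervals. For $\tau=iv$, the classical formulas for complete elliptic
integrals give
$$
\omega_1=\pi\theta_3^2,\qquad \omega_2=v\,\omega_1,\qquad
D\omega_i=\eta_i,\qquad D\eta_i=w\,\omega_i/4 .
$$
Let $V$ be the polynomial ring over $\Qb$ in four symbols
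$\omega_i,\eta_i$. The last two formulas extend $D$ to $R\otimes V$,
and elements of $R\otimes V$ define functions on $(0,1)$.

For $F_s\in R\otimes V$ and integers $n_s\geq1$, consider
\begin{equation}\label{iter}
\int_{0<\la_1<\dots<\la_r<1}\ \prod_{s=1}^r
F_s(\la_s)\,w(\la_s)^{n_s\ep-1}\,d\la_s .
\end{equation}
This converges when ${\rm Re}\,\ep$ is large. If $f$ is one of our
forms and has weight $k$, then $\varphi=f/\theta_3^{2k}$ lies in $R$.
By \eqref{jacobi},
$$
f(iv)\,v^j\,dv=-\pi^{1-k}\,\varphi\,\omega_1^{k-2-j}\omega_2^{\,j}\,\frac{d\la}w\ .
$$
So $Z(\ep)$ is a power of $\pi$ times an integral \eqref{iter}. We
prove the statement for all integrals \eqref{iter}.

{\it Step 1. Integrands vanishing to high order.} By a {\it fiber
integral} we mean the integral of $\prod|f_H|^{\al_H}$, with rational
weights, over the fiber over $\la\in(0,1)$ of a union of domains of
some $\mathcal B_{d+1}$. Fiber integrals are positive, and a product
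of fiber integrals is a fiber integral.

The functions $\omega_i,\eta_i$ are rational multiples of fiber
integrals and grow at most logarithmically. Each coefficient of $J_j$
is, up to sign, a sum of fiber integrals. By Theorem \ref{theta} and
Lemma \ref{mono}(i), this sum is an algebraic function. So each
summand is bounded by a constant times a power of $w$.

Apply Lemma \ref{mono}(iii) to a finite set of generators of the
$\Qb[\la]$-module $R_0$, and recall that $c_j^{-1}\in\PP$. We obtain
an integer $c$ such that every element of $w^cR_0\otimes V$ is a
$\PP$-linear combination of fiber integrals, each of which is $O(w)$.

Suppose that all $F_s$ lie in $w^cR_0\otimes V$. Then \eqref{iter} is
holomorphic in a half-plane containing $\ep=0$. By Fubini's theorem
and Lemma \ref{ring}, its Taylor coefficients at $0$ lie in $\PP$.

{\it Step 2. Reduction to Step 1.} Extend scalars to $\Qb(\ep)$. We
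have $D(Gw^{n\ep})=w^{n\ep}D_nG$, where $D_n=D+n\ep(1-2\la)$. Let
$\mathfrak a\subset R_0$ be the ideal of the cusps over $\la=0,1$. The
operator $D_n$ preserves $\mathfrak a^i\otimes V$ for every $i\in\Z$.

The space $(\mathfrak a^i/\mathfrak a^{i+1})\otimes V$ is a direct sum
over these cusps. At a cusp with ramification index $e$, the operator
$D_n$ acts as the scalar $\pm(i/e+n\ep)$ plus the derivation
$\eta_1\partial_{\omega_1}+\eta_2\partial_{\omega_2}$. This derivation
is locally nilpotent, so the action is invertible. Hence every
$F\in R\otimes V$ can be written over $\Qb(\ep)$ as
$$
F=D_nG+F',\qquad F'\in w^cR_0\otimes V .
$$

Insert this for $F_s$ in \eqref{iter}, with $n=n_s$ and large $\ep$.
In the term with $D_nG$, integrate over $\la_s$. The contributions of
$\la_s=0$ and $\la_s=1$ vanish. The contributions of
$\la_s=\la_{s\pm1}$ are integrals \eqref{iter} of length $r-1$. By
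induction on $r$, every integral \eqref{iter} is a $\Qb(\ep)$-linear
combination of integrals treated in Step 1. This proves the first
statement of the theorem.

The second follows from
$\int_0^\infty f(iv)\,v^j\,dv=j!\,(2\pi)^{-j-1}L(f,j+1)$.
\hfill$\square$

\subsection{Proof of Lemma \ref{tensor}}\label{pf tensor}
Stratify $U_d\times U_{d'}$ according to which coordinates of the
first factor equal which coordinates of the second. Each stratum is
isomorphic to some $U_{d''}$, and a product of monomials restricts to
a monomial on it. The K\"unneth formula and the exact sequences of the
stratification give the statement on tensor products of
representations. The same argument for $U_{d+1}\times_XU_{d'+1}$ and
for $U_d\times X$ gives the two statements on sheaves.

For duals, by Poincar\'e duality it suffices to show that the ordinary
cohomology $H^i(U_d,L(F))$ is hypergeometric. Let $\iota$ be the
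embedding of $U_d$ into $\overline M_{0,d+3}$. This space is smooth
and proper over $\Z$, and its boundary is a divisor with normal
crossings. Each open stratum $T$ is a product of spaces $U_{d'}$
\cite{Kn}.

Near $T$, the boundary components through $T$ are given by
cross-ratios $y_1,\dots,y_c$. Write $F=F_0\prod y_i^{e_i}$, where
$F_0$ is invertible near $T$. The restriction of $F_0$ to $T$ is
invertible over $\Z$, so it is a product of monomials. If some $e_i$
is not divisible by $4m$, then $R\iota_*L(F)$ vanishes on $T$.
Otherwise the restriction of $R^b\iota_*L(F)$ to $T$ is a sum of
copies of $L(F_0)(-b)$. So every constituent of $H^i(U_d,L(F))$ occurs
in some $H^a_c(T,L(F_0))(-b)$. The latter is hypergeometric by the
statement on tensor products. \hfill$\square$

\subsection{Proof of Lemma \ref{push}}\label{pf push}
Let $\GG=R^i\pi_!L(F)(r)$. The group $H^0_c$ of a lisse sheaf on $X$
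vanishes. So the Leray spectral sequence has two adjacent columns and
degenerates. Hence $H^1_c(X,\GG)$ is hypergeometric. In the exact
sequence
$$
H^0(X,\GG)\to\GG^{I_0}\oplus\GG^{I_1}\oplus\GG^{I_\infty}\to H^1_c(X,\GG),
$$
the first group maps injectively to each of the three summands. Hence
each $\GG^{I_s}$ embeds into $H^1_c(X,\GG)$ and is hypergeometric.

Fix $s$. For a lisse sheaf $\FF$, let $\FF^u$ be the largest subspace
of its generic fiber on which $I_s$ acts unipotently. It is a
representation of the decomposition group at $s$. Since $I_s$ is
procyclic, the functor $\FF\mapsto\FF^u$ is exact. Let
$N:\GG^u\to\GG^u(-1)$ be the logarithm of the monodromy. Then $N^a$
embeds $\ker N^{a+1}/\ker N^a$ into $\GG^{I_s}(-a)$. So all
constituents of $\GG^u$ are hypergeometric representations of $G_K$.
By exactness, the same holds for $\FF^u$ whenever $\FF$ is
hypergeometric. This proves the statement on $\FF^{I_s}\subset\FF^u$.

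For the cohomology, we may assume that $\FF$ is irreducible. Then
$H^2_c(X,\FF)$ is zero unless $\FF$ is geometrically constant, in
which case it equals $\FF^{I_0}(-1)$. So $H^2_c$ of every
hypergeometric sheaf is hypergeometric. Finally, write
$\FF=\GG_2/\GG_1$ with $\GG_1\subset\GG_2\subset\GG$. The group
$H^1_c(X,\GG_2)$ embeds into $H^1_c(X,\GG)$, and the sequence
$$
H^1_c(X,\GG_2)\to H^1_c(X,\FF)\to H^2_c(X,\GG_1)
$$
is exact. Hence $H^1_c(X,\FF)$ is hypergeometric. \hfill$\square$

\subsection{Proof of Theorem \ref{cover}}\label{pf cover}

\begin{lemma}\label{geom}
Every irreducible representation of $G_0$ is a constituent of the
geometric monodromy of a hypergeometric sheaf.
\end{lemma}

\begin{proof}
Let $W$ be the module of local solutions of \eqref{pde}, with the
parameters $\al+\ep$ and $\ga+\ep$, that are holomorphic in $\ep$. It
is free of rank $m+1$ over $\OO$, and $W/\ep W$ is the monodromy
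representation of \eqref{pde2}. By Theorem \ref{theta}, the integrals
$J_j(\ep)$ form a basis of $W$.

By Lemma \ref{lem pde}, integration defines a map
$H_m(U_\la,\LL)\to W$ which commutes with monodromy. By Section
\ref{reg}, its image $W'$ contains a nonzero multiple of each
$J_j(\ep)$. So $W'$ is free of the same rank as $W$, and the monodromy
has the same traces on both. Hence $W/\ep W$ and $W'/\ep W'$ have the
same constituents.

The space $W'/\ep W'$ is a quotient of
$H_m(U_\la,\LL)/\ep H_m(U_\la,\LL)$. The latter embeds into
$$
H_m(U_\la,\LL/\ep\LL)\ \cong\ H^m_c(U_\la,\LL/\ep\LL).
$$
The weights \eqref{weights} lie in $\frac1{4m}\Z$. By the comparison
theorem, the last space is the fiber of a sheaf $R^m\pi_!L(F)$.

By Lemma \ref{mono}(i), $W/\ep W$ is a faithful representation of the
finite group $\Gamma(2)/\Gamma_*$. By Burnside's theorem, its tensor
powers contain all irreducible representations of this group. By Lemma
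\ref{mono}(ii), $G_0$ is a quotient of this group. It remains to apply
Lemma \ref{tensor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
An irreducible representation $\rho$ of $G_0$ defines a geometrically
irreducible sheaf $\FF_\rho$ on $X$, and $\la_*\Qb_\ell$ is a sum of
such sheaves. By Lemma \ref{geom}, there is an irreducible
hypergeometric sheaf $\FF$ whose geometric monodromy contains $\rho$.
This monodromy is semisimple by Clifford's theorem. Let $H\neq0$ be
the $G_K$-module of geometric homomorphisms $\FF_\rho\to\FF$. The
evaluation map $\FF_\rho\otimes H\to\FF$ is injective, and hence is an
isomorphism.

Suppose first that $\FF_\rho^{I_s}\neq0$ for $s=0$ or $s=1$. This
space is a summand of the space of functions on the cusps over $s$, so
$G_K$ acts on it trivially. Hence $\FF^{I_s}$ is a nonzero sum of
copies of $H$. By Lemmas \ref{push} and \ref{tensor}, $H$ and its dual
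$H^*$ are hypergeometric. Then $\FF_\rho\subset\FF\otimes H^*$ is
hypergeometric.

The inertia subgroups of $G_0$ at $0$ and $1$ are generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. They
intersect trivially. So the sum of the two permutation representations
on their cosets is faithful. By Frobenius reciprocity, all its
constituents are covered by the preceding paragraph. By Burnside's
theorem and Lemma \ref{tensor}, every $\FF_\rho$ is hypergeometric.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf main}
Let $\mathcal V$ be the sheaf of first cohomology groups of the
Legendre family $y^2=p(x)$. It equals $R^1\pi_!L(p^{2m})$ for
$\pi:U_2\to X$, so it is hypergeometric.

Over the function field of $Y$, write the universal elliptic curve as
$y^2=(x-e_1)(x-e_2)(x-e_3)$, where $\la=(e_3-e_1)/(e_2-e_1)$. Its
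$4$-torsion is rational, so $e_2-e_1$ is a square. Hence the universal
curve is the pullback of the Legendre family.

By Deligne \cite{De}, the restriction to $G_K$ of $\rho_f$ or of its
dual, depending on the normalization, is a subquotient of
$$
H^1_c\big(Y,\,{\rm Sym}^{k-2}\la^*\mathcal V\big)\ =\
H^1_c\big(X,\ \la_*\Qb_\ell\otimes{\rm Sym}^{k-2}\mathcal V\big).
$$
The sheaf on the right is hypergeometric by Theorem \ref{cover} and
Lemma \ref{tensor}. Its cohomology is hypergeometric by Lemma
\ref{push}, and so is the dual of its cohomology by Lemma
\ref{tensor}. \hfill$\square$

\section{Appendix A: The determinant}

The entries of ${\rm PM}(\la)$ are modular functions of unbounded
level, while its determinant has the elementary form familiar from
\cite{V, DT}.

\begin{lemma}
Put $\nu=(m+1)(4m-1)/12$. Then
$$
\det{\rm PM}(\la)=(S_0S_1\cdots S_m)^2\,\big(\la(1-\la)\big)^{-\nu}.
$$
\end{lemma}

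\begin{proof}
Write \eqref{pde2} as $\la(\la-1)I_\la=AI$. The diagonal entry of $A$
at $x^i$ is $i-(1+\la)\ga i^2-(2m-1)\la/4$. So the trace of $A$ is
$\nu(1-2\la)$, and the determinant is a constant times $w^{-\nu}$. By
\eqref{scaled}, as $\la\to0$, the polynomial $\la^{j-\ga j^2}J_j$
tends to a polynomial whose lowest term is $S_jS_{m-j}(-x)^j$. Since
$\sum_j(j-\ga j^2)=\nu$, this gives the constant.
\end{proof}

\section{Appendix B: Integrals of different dimensions}

The paper \cite{MV} was prompted by Dixon's identity between
hypergeometric integrals of different dimensions. Theorem \ref{theta}
gives another family of such identities. For the integrals of
dimension $m$, put
$$
T^m_j(\la)=c_j^{-1}\,(1-\la)^{m/2}\,J_j(0,\la).
$$

\begin{corollary}
For every integer $h\geq1$,
$$
T^m_j\ =\ \sum_{\substack{0\leq r\leq hm\\ r\equiv\pm j\ (2m)}}T^{h^2m}_{hr}\ .
$$
\end{corollary}

\begin{proof}
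By Theorem \ref{theta}, $\theta_3T^m_j$ is the sum of $q^{n^2/2m}$
over $n\equiv\pm j$ modulo $2m$. Likewise $\theta_3T^{h^2m}_{hr}$ is
the sum of $q^{n^2/2m}$ over $n\equiv\pm r$ modulo $2hm$. The first
set of integers is the disjoint union of the sets of the second kind.
\end{proof}

\begin{thebibliography}{FLNO}

\bibitem[AK]{AK} K. Aomoto, M. Kita, {\it Theory of hypergeometric
functions}, Springer, 2011.

\bibitem[B1]{B1} F. Brown, {\it Multiple zeta values and periods of
moduli spaces $\overline{\mathfrak M}_{0,n}$}, Ann. Sci. \'Ec. Norm.
Sup\'er. 42 (2009).

\bibitem[B2]{B2} F. Brown, {\it Multiple modular values and the
relative completion of the fundamental group of $M_{1,1}$}, preprint,
2014.

\bibitem[CF]{CF} C. Consani, C. Faber, {\it On the cusp form motives
in genus 1 and level 1}, arXiv:math/0504418.

\bibitem[CGL]{CGL} M. Cheng, T. Gannon, G. Lockhart, {\it Modular
exercises for four-point blocks I}, preprint, 2020.

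\bibitem[De]{De} P. Deligne, {\it Formes modulaires et
repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki 355 (1969).

\bibitem[DF]{DF} V. Dotsenko, V. Fateev, {\it Conformal algebra and
multipoint correlation functions in 2D statistical models}, Nuclear
Phys. B 240 (1984).

\bibitem[DM]{DM} M. L. Dawsey, D. McCarthy, {\it Hypergeometric
functions over finite fields and modular forms: a survey and new
conjectures}, 2021.

\bibitem[DT]{DT} A. Douai, H. Terao, {\it The determinant of a
hypergeometric period matrix}, Invent. Math. 128 (1997).

\bibitem[FLNO]{FLNO} V. Fateev, A. Litvinov, A. Neveu, E. Onofri, {\it
A differential equation for a four-point correlation function in
Liouville field theory and elliptic conformal blocks}, J. Phys. A 42
(2009).

\bibitem[KM]{KM} N. Katz, B. Mazur, {\it Arithmetic moduli of elliptic
curves}, Princeton, 1985.

\bibitem[Kn]{Kn} F. Knudsen, {\it The projectivity of the moduli space
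of stable curves II}, Math. Scand. 52 (1983).

\bibitem[KY]{KY} M. Kita, M. Yoshida, {\it Intersection theory for
twisted cycles I, II}, Math. Nachr. 166, 168 (1994).

\bibitem[Ma]{Ma} Yu. Manin, {\it Iterated integrals of modular forms
and noncommutative modular symbols}, in: Algebraic geometry and number
theory, Birkh\"auser, 2006.

\bibitem[MV]{MV} D. Mukherjee, A. Varchenko, {\it Determinants of the
hypergeometric period matrices of an arrangement and its dual}, Ann.
Comb. 13 (2009).

\bibitem[RV]{RV} D. Roberts, F. Rodriguez Villegas, {\it
Hypergeometric motives}, Notices Amer. Math. Soc. 69 (2022).

\bibitem[RW]{RW} E. Rowell, H. Wenzl, {\it $SO(N)_2$ braid group
representations are Gaussian}, Quantum Topol. 8 (2017).

\bibitem[S]{S} A. Selberg, {\it Bemerkninger om et multipelt
integral}, Norsk Mat. Tidsskr. 26 (1944).

\bibitem[SV]{SV} V. Schechtman, A. Varchenko, {\it Arrangements of
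hyperplanes and Lie algebra homology}, Invent. Math. 106 (1991).

\bibitem[V]{V} A. Varchenko, {\it The Euler beta-function, the
Vandermonde determinant, the Legendre equation, and critical values of
linear functions on a configuration of hyperplanes I}, Math. USSR Izv.
35 (1990).

\bibitem[W]{W} A. Weil, {\it Jacobi sums as ``Gr\"ossencharaktere''},
Trans. Amer. Math. Soc. 73 (1952).

\bibitem[WW]{WW} E. T. Whittaker, G. N. Watson, {\it A course of
modern analysis}, 4th ed., Cambridge, 1927.

\end{thebibliography}

\end{document}
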